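\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Field}{\mathbb{F}}
\newcommand{\Conf}{\mathbb{P}}
\newcommand{\Fam}{\mathcal{H}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Wref}{W(F\vdash\bot)}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}

\title{From Small Polynomial Calculus Space to Sublinear Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Atserias and Dalmau proved that a $k$-CNF formula with a resolution refutation in space~$s$ has one in width $s+k$. Filmus, Lauria, Mik\v{s}a, Nordstr\"om, and Vinyals gave an elementary proof and asked whether the inequality extends to monomial space in polynomial calculus. The best general result so far, due to Galesi, Ko{\l}odziejczyk, and Thapen, gives width $O(s^2)+k$, and so cannot yield space lower bounds above $\sqrt{n}$ for formulas over $n$ variables. We prove that monomial space~$s$, over any field, implies resolution width $k+O(n^{5/7}s^{2/7}\log^{4/7}n)$. Hence, for formulas of linear width the Atserias--Dalmau inequality holds in polynomial calculus up to a factor $O(\log^2 n)$. In particular, every bounded-width CNF formula that requires linear degree, or exponential length in resolution, requires monomial space $\Omega(n/\log^2 n)$, while space $O(n)$ always suffices.
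\end{abstract}

\section{Introduction}

A \emph{resolution refutation} shows that a formula in conjunctive normal form (CNF) is unsatisfiable by deriving new clauses from old ones until the empty clause appears. Its \emph{length} is the number of clauses, its \emph{width} is the size of the largest clause, and its \emph{space} is the number of clauses that have to be stored at the same time while it is being checked. \emph{Polynomial calculus}~\cite{CEI96}, which we consider in the version PCR of~\cite{ABRW02}, reasons with polynomial equations instead of clauses. Here \emph{degree} takes the place of width, and space is measured by the number of stored monomials.

In resolution, a width lower bound is enough to control both of the other measures. Ben-Sasson and Wigderson~\cite{BW01} showed that a $k$-CNF formula, for constant~$k$, whose width is linear in the number of variables requires exponential length. Atserias and Dalmau~\cite{AD08} showed that a refutation in space~$s$ implies a refutation in width
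\begin{equation}\label{eq:AD}
  \Wref \le s+k-3 .
\end{equation}
Filmus et al.~\cite{FLMNV14} reproved~\eqref{eq:AD} by a direct transformation of refutations. They explained why their transformation is unlikely to work for PCR, and asked whether PCR space is nevertheless an upper bound on degree, or even on resolution width.

Linear lower bounds on PCR space have come from arguments that exploit the structure of the formula. This is the case for random $k$-CNF formulas~\cite{BG15,BBGHMW17} and for formulas of large width in which every variable has been replaced by an exclusive or~\cite{FLMNV13}. The first inequality valid for all formulas is due to Galesi, Ko{\l}odziejczyk, and Thapen~\cite{GKT25}, who proved that PCR space~$s$ implies resolution width $O(s^2)+k$. For a formula of linear width over $n$ variables this gives space $\Omega(\sqrt n)$, which is a quadratic distance from the general upper bound $O(n)$. Even for particular families it has taken additional work to narrow this gap. For instance, Austrin and Risse~\cite{AR22} obtained the bound $\Omega(n/\log n)$ for Tseitin formulas over expanders of large enough degree by embedding hard instances into them.

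\subsection{Our Contributions}

We show that the gap is at most polylogarithmic for \emph{every} formula of linear width. Our main result is that if $F$ is a $k$-CNF formula over $n$ variables and $m=\Wref-k$ is positive, then every PCR refutation of $F$, over any field, has monomial space
\begin{equation}\label{eq:intro}
  s=\Omega\!\left(\Bigl(\frac{m}{n}\Bigr)^{5/2}\cdot\frac{m}{\log^2 n}\right).
\end{equation}
Nothing is assumed about the structure of~$F$, and arbitrary semantic inferences are allowed. The bound improves on~\cite{GKT25} as soon as $m=\omega(n^{5/6}\log^{2/3}n)$. For $m=\Omega(n)$ it is within a factor $O(\log^2 n)$ of optimal, and it answers both questions of~\cite{FLMNV14} for such formulas up to this factor. It follows that every linear degree lower bound, and every $2^{\Omega(n)}$ lower bound on resolution length, for formulas of bounded width translates into a space lower bound $\Omega(n/\log^2 n)$ for PCR. We do not know how to remove the logarithms, and for formulas of small width the bound of~\cite{GKT25} remains the stronger one.

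As in~\cite{GKT25}, the proof works with the families of partial assignments from~\cite{AD08} and homes in on shorter and shorter intervals of the refutation that start with a true configuration and end with a false one. The difference lies in how progress is made. We follow a whole probability distribution of assignments, under which monomials of more than logarithmic degree are negligible (when $m=\Omega(n)$). A dimension argument then provides many candidate intervals, no large number of which can use the same monomials of low degree. Since these monomials have short descriptions, we run out of possibilities after few rounds. Two further ingredients are borrowed. The analysis of our random assignments is a variant of the restriction argument in~\cite{CEI96,BW01}, and the way we keep the distribution spread out is the density-restoring step from query-to-communication lifting~\cite{GLMWZ16}.

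\subsection{Outline of This Paper}

Section~\ref{sec:prelims} fixes notation, and Section~\ref{sec:main} contains the proof of the space-width inequality. In Section~\ref{sec:applications} we derive space lower bounds from length and degree lower bounds, with graph colouring as an example. Section~\ref{sec:linear} discusses what separates our result from a linear bound, and Section~\ref{sec:conclusion} concludes.

\section{Preliminaries}\label{sec:prelims}

A \emph{literal} is a variable $x$ or its negation $\ol{x}$, and $\ol{\ol{x}}=x$. A \emph{clause} is a disjunction and a \emph{term} is a conjunction of literals; we treat both as sets. A \emph{$k$-CNF formula} is a conjunction of clauses with at most $k$ literals each, where $k\ge1$. A \emph{partial assignment} is a set of literals without a complementary pair, namely the literals that it makes true. It \emph{assigns} $x$ if it contains $x$ or~$\ol{x}$, and it \emph{falsifies} a clause if it contains the negations of all its literals. The \emph{value} of a term is $1$ if all its literals are true and $0$ otherwise. We write $[a,b]$ for an interval of integers.

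The resolution rule derives $C\lor D$ from $C\lor x$ and $D\lor\ol{x}$. We write $\Wref$ for the least $w$ such that the empty clause can be derived from $F$ using only clauses with at most $w$ literals. If $F$ is unsatisfiable and has $n$ variables, then $\Wref\le n$.

In PCR over a field $\Field$ there is one formal variable for every literal. A total assignment gives it the value $0$ if the literal is true and $1$ if it is false, and a clause is encoded by the product of its literals. A \emph{configuration} is a set of polynomials, and a total assignment \emph{satisfies} it if all these polynomials vanish. A partial assignment \emph{satisfies} (\emph{falsifies}) a configuration if all (none) of the total assignments extending it satisfy the configuration.

A \emph{PCR refutation} of $F$ is a sequence of configurations $(\Conf_0,\ldots,\Conf_\tau)$ with $\Conf_0=\emptyset$ and $1\in\Conf_\tau$, in which each configuration arises from the previous one by one of the following steps:
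\begin{description}
\item[Axiom download] Add the encoding of a clause of $F$, or a polynomial $x^2-x$ or $x+\ol{x}-1$.
\item[Inference] Add a linear combination of two stored polynomials, or the product of a stored polynomial and a formal variable.
\item[Erasure] Remove a polynomial.
\end{description}
The \emph{degree} of the refutation is the largest degree of a polynomial in it. Its \emph{(monomial) space} is the largest number of distinct monomials in a configuration, where the constant $1$ counts as a monomial. Lower bounds for this measure also hold if monomials are counted with repetitions.

Let us say that a clause is \emph{available} if it belongs to $F$ or has the form $x\lor\ol{x}$. We use only the following two properties of a refutation in space~$s$.
\begin{enumerate}
\item[(R1)] No total assignment satisfies $\Conf_\tau$, and all of them satisfy $\Conf_0$. For every $t<\tau$ there is an available clause $C_t$ such that every total assignment satisfying $\Conf_t$ and $C_t$ satisfies $\Conf_{t+1}$.
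\item[(R2)] For every $t$ there are terms $T_{t,1},\ldots,T_{t,s}$ and a linear subspace $U_t\subseteq\Field^s$ such that a total assignment satisfies $\Conf_t$ if and only if the vector of values of $T_{t,1},\ldots,T_{t,s}$ lies in~$U_t$.
\end{enumerate}
Property (R1) is soundness. For (R2), note that a monomial has the same value as the term consisting of the negations of its literals, and that every polynomial in $\Conf_t$ is a linear form in these values. If there are fewer than $s$ monomials, we pad with empty terms. Both properties continue to hold if any polynomial implied by the current configuration may be inferred in one step.

\section{From Monomial Space to Width}\label{sec:main}

This section is devoted to the proof of the following theorem, from which~\eqref{eq:intro} follows by solving for~$s$.

\begin{theorem}\label{th:main}
Let $F$ be a $k$-CNF formula over $n\ge2$ variables that has a PCR refutation in monomial space~$s$ over some field. Then
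\[
  \Wref\le k+40\,n^{5/7}s^{2/7}(\ln n)^{4/7}.
\]
\end{theorem}

The plan is as follows. From a width lower bound we obtain a random partial assignment, called a \emph{seed}, that is unlikely to be compatible with any large fixed set of literals. We then proceed in rounds, maintaining a set $\alpha$ of literals, a set of seeds compatible with~$\alpha$, and an interval of the refutation. Each of these seeds can be extended so as to satisfy the first configuration of the interval and falsify the last one. In every round we first enlarge $\alpha$ until terms with many literals outside $\alpha$ are false for almost all seeds. What remains of a configuration is a linear system in a few short terms. We then find $sn$ subintervals such that each list of short terms is used in at most $s$ of them, and move to a subinterval in which the number of possibilities has dropped by a factor~$n$. As the rounds do not use up much probability, we can go on until no possibility is left, which is a contradiction.

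We fix a refutation $(\Conf_0,\ldots,\Conf_\tau)$ in space~$s$, with terms and subspaces as in (R2), and assume towards a contradiction that $m=\Wref-k$ exceeds $40\,n^{5/7}s^{2/7}(\ln n)^{4/7}$. Put $q=\lfloor m/4\rfloor$. Then $9\,n^{5/7}s^{2/7}(\ln n)^{4/7}\le q\le n/4$, and since $9^{7/2}>1600$ we have
\begin{equation}\label{eq:assumption}
  1\le s\le\frac{q^{7/2}}{1600\,n^{5/2}\ln^2 n}\le\frac n4 .
\end{equation}
The other parameters are
\[
  \eps=\frac{1}{64s^3n},\qquad
  \lambda=\ln\frac1\eps,\qquad
  d=\bigl\lceil 24\,(n/q)^{3/2}\ln n\bigr\rceil,\qquad
  \Lambda=4sd .
\]
Here $d$ separates short terms from long ones and $\Lambda$ is the number of rounds. By~\eqref{eq:assumption} we have $1\le\lambda\le4\ln n$, and clearly $d\le25(n/q)^{3/2}\ln n$. Together with~\eqref{eq:assumption} this gives
\begin{equation}\label{eq:params}
  \Lambda\lambda\le\frac{q^2}{4n},\qquad
  d^2\ge\frac{32\,n^3\lambda^2}{q^3},\qquad
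  \Lambda=4sd\le q .
\end{equation}

We begin with the form in which the width lower bound is used. It is essentially from~\cite{AD08}, and we include the short proof.

\begin{lemma}[\cite{AD08}]\label{lem:family}
There is a family $\Fam$ of partial assignments that contains $\emptyset$, is closed under subsets, and has the following property: if $\beta\in\Fam$, $|\beta|<m$, and $C$ is an available clause, then $\beta\cup\{\ell\}\in\Fam$ for some $\ell\in C$.
\end{lemma}

\begin{proof}
Let $w=\Wref-1=m+k-1$, and let $\mathcal D$ be the set of clauses derivable from $F$ in width~$w$. It contains all clauses of $F$ but not the empty clause. Let $\Fam$ consist of the partial assignments that falsify no clause in~$\mathcal D$. This family contains $\emptyset$ and is closed under subsets.

Suppose that $\beta\in\Fam$ has size at most $w$ and does not assign~$x$. If neither $\beta\cup\{x\}$ nor $\beta\cup\{\ol x\}$ were in $\Fam$, we could resolve the two falsified clauses over $x$. The result would be falsified by~$\beta$, so it would have at most $w$ literals and belong to $\mathcal D$, which is impossible. Hence, if $|\beta|<m$, we can extend $\beta$ within $\Fam$ to all of the at most $k$ variables of~$C$. The extension does not falsify $C$, and so it contains some $\ell\in C$.
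\end{proof}

A small assignment in $\Fam$ may determine the values of many variables. It is important that we are not charged for these.

\begin{definition}\label{def:admissible}
Let $\sigma\in\Fam$ with $|\sigma|<m$. The set of literals \emph{forced} by $\sigma$ is
$\Fr(\sigma)=\{\ell : \sigma\cup\{\ol\ell\}\notin\Fam\}$.
A set $\omega$ of literals is \emph{$\sigma$-admissible} if $\sigma\cup(\omega\setminus\Fr(\sigma))\in\Fam$. Its \emph{cost} with respect to $\sigma$ is $|\omega\setminus\Fr(\sigma)|$.
\end{definition}

By Lemma~\ref{lem:family}, $\Fr(\sigma)$ is a partial assignment that contains $\sigma$, and it can only grow when $\sigma$ grows.

\begin{observation}\label{obs:admissible}
Let $\omega$ be $\sigma$-admissible.
\begin{enumerate}
\item[(a)] Every subset of $\omega$ is $\sigma$-admissible.
\item[(b)] The set $\omega\cup\sigma$ is a partial assignment.
\item[(c)] If $|\sigma|$ plus the cost of $\omega$ is less than $m$ and $C$ is an available clause, then $\omega\cup\{\ell\}$ is $\sigma$-admissible for some $\ell\in C$.
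\end{enumerate}
\end{observation}

\begin{proof}
Let $\beta=\sigma\cup(\omega\setminus\Fr(\sigma))$. Part (a) holds since $\Fam$ is closed under subsets. For (b), note that $\omega\cup\sigma\subseteq\beta\cup\Fr(\sigma)$. Both $\beta$ and $\Fr(\sigma)$ are partial assignments, and $\ol\ell\in\beta$ implies $\sigma\cup\{\ol\ell\}\in\Fam$, that is, $\ell\notin\Fr(\sigma)$. For (c), apply Lemma~\ref{lem:family} to $\beta$ and use closure under subsets.
\end{proof}

Next we construct the seeds.

\begin{lemma}\label{lem:seeds}
There are a set $\alpha_0$ of literals and a probability distribution on assignments $\sigma\in\Fam$ with $|\sigma|\le2q$ and $\alpha_0\subseteq\Fr(\sigma)$ such that for every set $\alpha$ of literals
\begin{align}
  \Pr[\text{$\alpha$ is $\sigma$-admissible}]
    &\le\exp\bigl(-q\,|\alpha\setminus\alpha_0|^2/(4n^2)\bigr),\label{eq:seed1}\\
  \Pr[\text{$\alpha$ is $\sigma$-admissible and has cost at least $q$}]
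    &\le\exp\bigl(-q^2/(2n)\bigr).\label{eq:seed2}
\end{align}
\end{lemma}

\begin{proof}
Choose $\sigma_0$ to maximize $|\Fr(\sigma)|-(n/q)|\sigma|$ over all $\sigma\in\Fam$ with $|\sigma|\le2q$, and let $\alpha_0=\Fr(\sigma_0)$. The maximum is nonnegative and $|\alpha_0|\le n$, so $|\sigma_0|\le q$. For $i=1,\ldots,q$, pick a literal $\ell_i$ independently and uniformly among all $2n$ literals. Let $\sigma_i=\sigma_{i-1}\cup\{\ell_i\}$ if this set is in $\Fam$, and $\sigma_i=\sigma_{i-1}$ otherwise. The seed is $\sigma=\sigma_q$. By the choice of $\sigma_0$ we have
\begin{equation}\label{eq:propagation}
  |\Fr(\sigma_i)\setminus\alpha_0|\le in/q\qquad\text{for all $i$.}
\end{equation}

If $\ell_i$ is the negation of a literal in $\alpha\setminus\Fr(\sigma_{i-1})$, then $\ell_i$ is added to the seed, and $\alpha$ is not $\sigma$-admissible by Observation~\ref{obs:admissible}(b). Call this a \emph{hit}. Given the first $i-1$ steps, step $i$ is a hit with probability $|\alpha\setminus\Fr(\sigma_{i-1})|/(2n)$.

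For~\eqref{eq:seed1}, let $z=|\alpha\setminus\alpha_0|$. We may assume $z\le n$, since otherwise $\alpha$ is never admissible. By~\eqref{eq:propagation}, the probability that there is no hit is at most
\[
  \exp\Bigl(-\frac1{2n}\sum_{i=0}^{q-1}\max\{0,\,z-in/q\}\Bigr)
  \le\exp\Bigl(-\frac1{2n}\int_0^{zq/n}(z-yn/q)\,dy\Bigr)
  =\exp\Bigl(-\frac{qz^2}{4n^2}\Bigr).
\]
The event in~\eqref{eq:seed2} implies that for every $i$ we have $|\alpha\setminus\Fr(\sigma_{i-1})|\ge q$ and step $i$ is not a hit. This has probability at most $(1-q/(2n))^q$.
\end{proof}

From now on, $\Pr$ refers to this distribution, and a \emph{seed} is an element of its support. Combining the two bounds shows that a set of literals that is admissible with reasonable probability is usually cheap.

\begin{lemma}\label{lem:cheap}
Let $A$ be a set of seeds and let $\alpha$ be $\sigma$-admissible for all $\sigma\in A$. If $\Pr[A]\ge\eps^{\Lambda-1+|\alpha\setminus\alpha_0|/d}$, then the seeds in $A$ for which $\alpha$ has cost less than $q$ have total probability at least $\Pr[A]/2$.
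\end{lemma}

\begin{proof}
Let $z=|\alpha\setminus\alpha_0|$. By~\eqref{eq:seed1} we have $qz^2/(4n^2)\le\Lambda\lambda+z\lambda/d$. Suppose that $z\lambda/d>q^2/(4n)$. Then $\Lambda\lambda<z\lambda/d$ by~\eqref{eq:params}, so that $z<8n^2\lambda/(qd)$. This gives $z\lambda/d<8n^2\lambda^2/(qd^2)\le q^2/(4n)$, again by~\eqref{eq:params}, which is a contradiction. Hence $\Lambda\lambda+z\lambda/d\le q^2/(2n)$, and so $\Pr[A]\ge\eps^{-1}\exp(-q^2/(2n))$. Since $\eps\le1/2$, the lemma follows from~\eqref{eq:seed2}.
\end{proof}

The subintervals will be supplied by the next lemma, which is a general fact about sequences of events. Note that the events may shrink arbitrarily fast, and only their growth is restricted.

\begin{lemma}\label{lem:intervals}
Let $r,s\ge1$ be integers and $\eta=1/(8sr)$. Let $Z_a,\ldots,Z_b$ be events in a finite probability space with measure $\mu$ such that $\mu(Z_a)\le\eta/2$, $\mu(Z_b)\ge1-\eta/2$, and $\mu(Z_{t+1}\setminus Z_t)\le\eta/2$ for $a\le t<b$. Then there are intervals $I_j=[a_j,b_j]\subseteq[a,b]$, for $j=1,\ldots,r$, such that:
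\begin{enumerate}
\item[(a)] $\mu(Z_{b_j}\setminus Z_{a_j})\ge\eta$ for every $j$.
\item[(b)] If $1\le p\le s+1$, $j_1<\cdots<j_p$, and $t_i\in I_{j_i}$ for all $i$, then $Z_{t_p}\not\subseteq Z_{t_1}\cup\cdots\cup Z_{t_{p-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=4s\eta=1/(2r)$. We choose $a_1,a_2,\ldots$ in turn so that $E_j=\bigcup_{i<j}Z_{a_i}$ has measure at most $(j-1)\theta$. Given $E_j$, let $f_j(t)=\mu(Z_t\setminus E_j)$. Then $f_j(a)\le\theta$ and $f_j(b)\ge1-\eta/2-(r-1)\theta>\theta$. Let $a_j$ be the last $t\in[a,b]$ with $f_j(t)\le\theta$. Then $a_j<b$ and $\mu(E_{j+1})\le j\theta$. As $f_j$ increases by at most $\eta/2$ per step,
\begin{equation}\label{eq:new-mass}
  \mu(Z_t\setminus E_j)>\theta-\eta/2\qquad\text{for all $t\in[a_j,b]$.}
\end{equation}
Since $\mu(Z_{a_j})\le j\theta\le1/2$, we have $\mu(Z_b\setminus Z_{a_j})\ge\eta$. Let $b_j$ be the first $t>a_j$ with $\mu(Z_t\setminus Z_{a_j})\ge\eta$. Then (a) holds, and
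\begin{equation}\label{eq:small-drift}
  \mu(Z_t\setminus Z_{a_j})<3\eta/2\qquad\text{for all $t\in[a_j,b_j]$.}
\end{equation}
In the situation of (b) we have $Z_{a_{j_i}}\subseteq E_{j_p}$ for all $i<p$. By~\eqref{eq:new-mass} and~\eqref{eq:small-drift},
\[
  \mu\Bigl(Z_{t_p}\setminus\bigcup_{i<p}Z_{t_i}\Bigr)
  \ge\mu(Z_{t_p}\setminus E_{j_p})-\sum_{i<p}\mu(Z_{t_i}\setminus Z_{a_{j_i}})
  >4s\eta-\frac\eta2-\frac{3s\eta}2>0 .\qedhere
\]
\end{proof}

We now define what is maintained from one round to the next, and what we remember about a configuration.

\begin{definition}\label{def:stage}
A \emph{stage} is a triple $(\alpha,A,[a,b])$, where $\alpha\supseteq\alpha_0$ is a set of literals, $A$ is a nonempty set of seeds, and $[a,b]\subseteq[0,\tau]$, with the following property. For every $\sigma\in A$ there is a set $\gamma_\sigma$ of at most $2sd$ literals such that $\alpha\cup\gamma_\sigma$ is $\sigma$-admissible, satisfies $\Conf_a$, and falsifies $\Conf_b$.
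\end{definition}

\begin{definition}\label{def:pattern}
A term $T$ is \emph{$\alpha$-short} if $|T\setminus\alpha|<d$, and \emph{$\alpha$-long} otherwise. The \emph{$\alpha$-pattern} of a time $t$ is the $s$-tuple whose $p$th entry is $T_{t,p}\setminus\alpha$ if $T_{t,p}$ is $\alpha$-short, and the symbol $*$ otherwise. A pattern \emph{occurs} in an interval if it is the pattern of some time in that interval.
\end{definition}

The following lemma describes one round and is the core of the argument.

\begin{lemma}\label{lem:round}
Let $(\alpha,A,[a,b])$ be a stage with $\Pr[A]\ge\eps^{\Lambda-1+|\alpha\setminus\alpha_0|/d}$. Then there are a set $\alpha'\supseteq\alpha$ and stages $(\alpha',A_j,I_j)$, for $j=1,\ldots,sn$, such that:
\begin{enumerate}
\item[(a)] $I_j\subseteq[a,b]$ and $\Pr[A_j]\ge\eps^{1+|\alpha'\setminus\alpha|/d}\Pr[A]$ for every $j$.
\item[(b)] Every $\alpha'$-pattern occurs in $I_j$ for at most $s$ values of~$j$.
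\end{enumerate}
\end{lemma}

\begin{proof}
Fix sets $\gamma_\sigma$ as in Definition~\ref{def:stage}. Put $r=sn$ and $\eta=1/(8sr)$, so that $\eta=8s\eps$.

\medskip\noindent\emph{Step 1: Enlarging $\alpha$.}
For a set $B$ of literals disjoint from $\alpha$, let $A(B)$ be the set of $\sigma\in A$ for which $\alpha\cup B\cup\gamma_\sigma$ is $\sigma$-admissible. Choose $B$ of maximum size subject to
\[
  \Pr[A(B)]\ge\eps^{|B|/d}\Pr[A] .
\]
The empty set qualifies, so $B$ exists. Let $\alpha'=\alpha\cup B$, and let $A'$ be the set of $\sigma\in A(B)$ for which $\alpha'$ has cost less than~$q$. By Lemma~\ref{lem:cheap}, applied to $A(B)$ and $\alpha'$, we have $\Pr[A']\ge\Pr[A(B)]/2$. Let $\mu$ be the distribution of $\sigma$ conditioned on~$A'$. If $B'$ is a set of $d$ literals disjoint from $\alpha'$, then $\Pr[A(B\cup B')]<\eps\Pr[A(B)]$ by the maximality of~$B$. Hence
\begin{equation}\label{eq:spread}
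  \mu\bigl(\{\sigma\in A':\text{$\alpha'\cup B'\cup\gamma_\sigma$ is $\sigma$-admissible}\}\bigr)\le2\eps .
\end{equation}

For $\sigma\in A'$, an \emph{extension of $\sigma$} will mean a $\sigma$-admissible set that contains $\alpha'\cup\gamma_\sigma$. There is enough room for the following operation.
\begin{enumerate}
\item[(E)] Let $X\subseteq X'$ be sets of at most $2sd$ variables, let $C$ be an available clause, and let $\omega$ be an extension of $\sigma$ that assigns all of~$X$. Then some extension of $\sigma$ assigns all of $X'$, agrees with $\omega$ on $X$, and contains a literal of~$C$.
\end{enumerate}
Indeed, delete from $\omega$ every literal that is neither in $\alpha'\cup\gamma_\sigma$ nor over a variable in~$X$. Then apply Observation~\ref{obs:admissible}(c) to $x\lor\ol x$ for each $x\in X'\setminus X$, and finally to~$C$. Before each application the cost is at most $(q-1)+2sd+2sd<2q$ by~\eqref{eq:params}. As $|\sigma|\le2q$ and $4q\le m$, the observation applies.

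\medskip\noindent\emph{Step 2: Ignoring long terms.}
In the rest of the proof, short terms, long terms, and patterns are taken with respect to~$\alpha'$. The \emph{window} of a short term $T$ is $T\setminus\alpha'$. The window of a long term $T$ is a fixed subset of $T\setminus\alpha'$ of size~$d$. Let $X_t$ be the set of variables in the windows of $T_{t,1},\ldots,T_{t,s}$, so that $|X_t|\le sd$. Say that $\sigma\in A'$ is \emph{clean at $t$} if no extension of $\sigma$ contains the window of a long term among $T_{t,1},\ldots,T_{t,s}$. By~\eqref{eq:spread} and Observation~\ref{obs:admissible}(a), for every $t$,
\begin{equation}\label{eq:clean}
  \mu(\{\sigma:\text{$\sigma$ is not clean at $t$}\})\le2s\eps=\eta/4 .
\end{equation}

Let $S$ be a pattern and $\omega$ a partial assignment that assigns all variables in~$S$. Define $v_S(\omega)\in\{0,1\}^s\subseteq\Field^s$ by evaluating the entries of $S$ as terms under $\omega$ and replacing every $*$ by~$0$. Let $Y_S(\sigma)$ be the set of vectors $v_S(\omega)$, where $\omega$ ranges over the extensions of $\sigma$ that assign all variables in~$S$. Writing $S_t$ for the pattern of~$t$, define
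\[
  Z_t=\{\sigma\in A':Y_{S_t}(\sigma)\not\subseteq U_t\}.
\]

Suppose that $\sigma$ is clean at $t$ and that $\omega$ is an extension of $\sigma$ assigning all of~$X_t$. Then every long term at time $t$ has a literal in its window that $\omega$ makes false. Every short term has the same value as its window, because $\alpha'\subseteq\omega$. By (R2) we obtain the following.
\begin{enumerate}
\item[(D)] The assignment $\omega$ satisfies $\Conf_t$ if $v_{S_t}(\omega)\in U_t$, and falsifies $\Conf_t$ otherwise. The same is true of the subset of $\omega$ consisting of $\alpha'$ and the literals over~$X_t$.
\end{enumerate}

\noindent\emph{Step 3: Choosing the intervals.}
We check the hypotheses of Lemma~\ref{lem:intervals} for $Z_a,\ldots,Z_b$.

If $\sigma\in Z_a$ is clean at $a$, then by (E) and (D) some extension of $\sigma$ falsifies~$\Conf_a$. This is impossible, since it contains $\alpha\cup\gamma_\sigma$, which satisfies~$\Conf_a$. So $\mu(Z_a)\le\eta/4$ by~\eqref{eq:clean}.

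If $\sigma$ is clean at $b$, use (E) to find an extension $\omega$ of $\sigma$ that assigns~$X_b$. It contains $\alpha\cup\gamma_\sigma$ and hence falsifies $\Conf_b$, so $v_{S_b}(\omega)\notin U_b$ by (D). Thus $\sigma\in Z_b$, and $\mu(Z_b)\ge1-\eta/4$.

Finally, suppose that $\sigma\in Z_{t+1}\setminus Z_t$ is clean at both $t$ and $t+1$. By (E) there is an extension $\omega$ of $\sigma$ that assigns $X_t\cup X_{t+1}$, contains a literal of the clause $C_t$ from (R1), and has $v_{S_{t+1}}(\omega)\notin U_{t+1}$. Since $\sigma\notin Z_t$, we have $v_{S_t}(\omega)\in U_t$. By (D), $\omega$ satisfies $\Conf_t$ and falsifies $\Conf_{t+1}$, contradicting (R1). So $\mu(Z_{t+1}\setminus Z_t)\le\eta/2$.

Let $I_j=[a_j,b_j]$, for $j=1,\ldots,r$, be the intervals given by Lemma~\ref{lem:intervals}.

\medskip\noindent\emph{Step 4: The new stages.}
Let $A_j$ be the set of seeds in $Z_{b_j}\setminus Z_{a_j}$ that are clean at both $a_j$ and~$b_j$. Then $\mu(A_j)\ge\eta/2$, and so
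\[
  \Pr[A_j]\ge\frac\eta4\Pr[A(B)]\ge\eps^{1+|B|/d}\Pr[A].
\]
For $\sigma\in A_j$, use (E) to find an extension $\omega$ of $\sigma$ that assigns $X_{a_j}\cup X_{b_j}$ and has $v_{S_{b_j}}(\omega)\notin U_{b_j}$. Since $\sigma\notin Z_{a_j}$, we have $v_{S_{a_j}}(\omega)\in U_{a_j}$. Let $\gamma'_\sigma$ consist of the literals of $\omega$ over $X_{a_j}\cup X_{b_j}$, of which there are at most $2sd$. Then $\alpha'\cup\gamma'_\sigma$ is $\sigma$-admissible, and by (D) it satisfies $\Conf_{a_j}$ and falsifies~$\Conf_{b_j}$. Hence $(\alpha',A_j,I_j)$ is a stage, and (a) holds.

To prove (b), suppose that the same pattern $S$ occurs at times $t_i\in I_{j_i}$ with $j_1<\cdots<j_{s+1}$. By Lemma~\ref{lem:intervals}(b), for every $p\le s+1$ there is a seed $\sigma$ that lies in $Z_{t_p}$ but in none of $Z_{t_1},\ldots,Z_{t_{p-1}}$. The set $Y_S(\sigma)$ is then contained in each of $U_{t_1},\ldots,U_{t_{p-1}}$ but not in~$U_{t_p}$. Therefore
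\[
  \Field^s\supsetneq U_{t_1}\supsetneq U_{t_1}\cap U_{t_2}\supsetneq\cdots\supsetneq U_{t_1}\cap\cdots\cap U_{t_{s+1}} ,
\]
which is impossible in a vector space of dimension~$s$.
\end{proof}

It remains to iterate Lemma~\ref{lem:round}. We cannot simply count patterns, since long terms become short as $\alpha$ grows, and this creates new patterns. We therefore count objects that also predict when each term will become short and what will be left of it at that point.

\begin{proof}[Proof of Theorem~\ref{th:main}]
A \emph{record} is an $s$-tuple in which every entry is either the symbol $\infty$ or a pair $(h,R)$, where $1\le h\le\Lambda$ and $R$ is a set of fewer than $d$ literals. There are fewer than $(2n)^d$ such sets and $\Lambda\le n$, so the number of records is at most
\begin{equation}\label{eq:records}
  \bigl(\Lambda(2n)^d\bigr)^s\le n^{3sd}<n^{\Lambda}.
\end{equation}

We will construct stages $(\alpha_i,A^{(i)},I^{(i)})$ for $i=0,\ldots,\Lambda$, with $\alpha_0\subseteq\alpha_1\subseteq\cdots$. Once $\alpha_1,\ldots,\alpha_i$ are defined, we say that a record \emph{$i$-fits} a time $t$ if the following holds for every $p\in[1,s]$:
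\begin{itemize}
\item If $T_{t,p}$ is $\alpha_h$-short for some $h\in[1,i]$, then the $p$th entry is $(h,T_{t,p}\setminus\alpha_h)$ for the least such~$h$.
\item Otherwise, the $p$th entry is $\infty$ or a pair whose first component is greater than~$i$.
\end{itemize}
Every time is $i$-fitted by at least one record. For $i\ge1$, a record that $i$-fits $t$ also $(i-1)$-fits~$t$. Moreover, such a record determines the $\alpha_i$-pattern of~$t$: an entry $(h,R)$ with $h\le i$ corresponds to $R\setminus\alpha_i$, and every other entry corresponds to~$*$.

Let $\Rec_i$ be the set of records that $i$-fit some time in~$I^{(i)}$. We maintain the invariants
\begin{equation}\label{eq:invariants}
  \Pr[A^{(i)}]\ge\eps^{\,i+|\alpha_i\setminus\alpha_0|/d}
  \qquad\text{and}\qquad
  |\Rec_i|<n^{\Lambda-i}.
\end{equation}
For $i=0$, take $\alpha_0$ from Lemma~\ref{lem:seeds}, let $A^{(0)}$ be the set of all seeds, and let $I^{(0)}=[0,\tau]$. This is a stage, with $\gamma_\sigma=\emptyset$, by (R1) and because $\alpha_0\subseteq\Fr(\sigma)$ for every seed. The invariants hold by~\eqref{eq:records}.

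For $1\le i\le\Lambda$, the first invariant allows us to apply Lemma~\ref{lem:round} to stage $i-1$. Let $\alpha_i$ be the resulting set $\alpha'$, and consider the $sn$ resulting stages $(\alpha_i,A_j,I_j)$. By part (a) of the lemma, each of them satisfies the first invariant. A record that $i$-fits a time in some $I_j$ belongs to $\Rec_{i-1}$, because $I_j\subseteq I^{(i-1)}$. As the record determines the $\alpha_i$-pattern of that time, part (b) shows that this happens for at most $s$ values of~$j$. By averaging, there is a $j$ for which at most $|\Rec_{i-1}|\cdot s/(sn)$ records $i$-fit a time in~$I_j$. Taking $(\alpha_i,A_j,I_j)$ as stage $i$ establishes~\eqref{eq:invariants}.

After $\Lambda$ rounds we have $|\Rec_\Lambda|<1$. But the interval $I^{(\Lambda)}$ is nonempty, and every time in it is $\Lambda$-fitted by some record. This contradiction proves the theorem.
\end{proof}

\section{Space Lower Bounds from Length and Degree}\label{sec:applications}

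Theorem~\ref{th:main} makes it possible to prove nearly optimal lower bounds on PCR space without examining PCR configurations at all. It is enough to know that the formula is hard with respect to one of three better understood measures.

\begin{corollary}\label{cor:linear}
Let $\delta>0$ be a constant, and let $F_n$ be unsatisfiable $k$-CNF formulas over $n$ variables with $k=o(n)$. Suppose that refuting $F_n$ requires
\begin{enumerate}
\item[(a)] width at least $\delta n$ in resolution, or
\item[(b)] degree at least $\delta n$ in PCR over some field, or
\item[(c)] length at least $2^{\delta n}$ in resolution.
\end{enumerate}
Then refuting $F_n$ in PCR requires monomial space $\Omega(n/\log^2 n)$ over every field.
\end{corollary}

\begin{proof}
Let $w=W(F_n\vdash\bot)$. By Theorem~\ref{th:main} it suffices to show that $w=\Omega(n)$, which is the assumption in case (a). A resolution refutation in width $w$ can be simulated line by line in PCR in degree $w+1$, which settles case (b). For (c), a refutation in width $w$ need not repeat any clause, and so has length at most $\sum_{i\le w}\binom{2n}{i}\le(2en/w)^w$. This is less than $2^{\delta n}$ if $w/n$ is below a positive constant depending on~$\delta$.
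\end{proof}

Every unsatisfiable CNF formula over $n$ variables can be refuted in resolution in space $n+O(1)$~\cite{ET01}, and hence in PCR in monomial space $O(n)$~\cite{ABRW02}. Corollary~\ref{cor:linear} is thus tight up to a factor $O(\log^2 n)$ for each formula to which it applies.

As an example we consider graph colouring. For a graph $G$ and an integer $c\ge3$, the $c$-CNF formula $\mathit{Col}(G,c)$ has a variable $x_{v,i}$ for every vertex $v$ and colour $i\in[1,c]$. Its clauses are $\bigvee_i x_{v,i}$ for every vertex~$v$, $\ol{x}_{v,i}\lor\ol{x}_{v,j}$ for every vertex $v$ and colours $i\ne j$, and $\ol{x}_{u,i}\lor\ol{x}_{v,i}$ for every edge $uv$ and colour~$i$. Beame, Culberson, Mitchell, and Moore~\cite{BCMM05} proved that for all constants $c\ge3$ and $\Delta>0$ there is a $\delta>0$ such that, if $G$ is drawn from the Erd\H{o}s--R\'enyi distribution $\mathcal G(N,\Delta/N)$, then with probability $1-o(1)$ the formula $\mathit{Col}(G,c)$ has no resolution refutation of length below $2^{\delta N}$. As the formula has $cN$ variables, Corollary~\ref{cor:linear} gives the following.

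\begin{corollary}\label{cor:colouring}
Let $c\ge3$ and $\Delta>0$ be constants, and let $G$ be drawn from $\mathcal G(N,\Delta/N)$. With probability $1-o(1)$, every PCR refutation of $\mathit{Col}(G,c)$, over any field, has monomial space $\Omega(N/\log^2N)$.
\end{corollary}

The formula is unsatisfiable with high probability once $\Delta$ is large enough in terms of~$c$. Linear degree lower bounds for colouring sparse random graphs were proved in~\cite{CRNPR23}, but the best earlier space lower bound that we are aware of is the bound $\Omega(\sqrt N)$ that follows from~\cite{GKT25}.

\section{From Linear Width to Linear Space?}\label{sec:linear}

The natural strengthening of Corollary~\ref{cor:linear} is that linear width implies \emph{linear} monomial space, as~\eqref{eq:AD} shows for clause space. We have neither proved nor refuted this. Let us indicate where our argument loses.

Assume that $m=\Omega(n)$. The seeds allow us to condition on events of probability $2^{-\Theta(n)}$, and in return we can reduce the number of records by a factor $2^{\Theta(n)}$. The lower bound on $s$ is therefore $n$ divided by the number of bits needed to record a single term. A long term has to be negligible even after a union bound over $s$ terms, and this forces the threshold $d$ to be logarithmic. Naming each of the up to $d$ literals of a short term takes another $\log n$ bits. For a linear bound along these lines, one would need records with a constant number of bits per term on average, such as the set of variables in all the short terms together. Such a record does not determine the pattern, however, and the dimension argument in Lemma~\ref{lem:round} would no longer apply.

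That dimension argument is also the only place where it matters that $U_t$ is a subspace. If $U_t$ could be an arbitrary subset of $\{0,1\}^s$, as in the functional calculus of~\cite{ABRW02}, then descending chains could have length $2^s$, and our proof would not give Theorem~\ref{th:main}.

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the space-width inequality of Atserias and Dalmau holds for monomial space in polynomial calculus, up to a factor $O(\log^2 n)$, for all formulas whose width is linear in the number of variables. For smaller width the inequality degrades polynomially in the ratio between width and number of variables.

Apart from removing the logarithms, it would be interesting to determine the right dependence on this ratio. We have no reason to believe that the exponent $5/2$ in~\eqref{eq:intro} is optimal. By analogy with the length-width relation of~\cite{BW01}, one may ask whether monomial space~$s$ implies width $k+\sqrt{ns}\cdot(\log n)^{O(1)}$. This would follow if monomial space~$s$ implied resolution length $n^{O(s+k)}$, as clause space~$s$ does by~\eqref{eq:AD}. We leave both questions open.

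\end{document}
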